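\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm,geometry}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\newcommand{\B}{\mathbb{B}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\muu}{\widehat{\mu}}

\begin{document}

\title[Products of balls and the Neumann spectral image]{Products of Balls and the Joint Spectral Image of Neumann Eigenvalues in High Dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
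We solve the problem of maximizing Neumann eigenvalues at fixed volume to leading order as the dimension $d$ tends to infinity, for all indices at once. For every bounded Lipschitz domain there is a Cartesian product of balls of the same volume whose entire spectrum dominates that of the domain, up to a factor $1+o(1)$ that is uniform in the domain and in the index. We also determine the joint image of the first $d$ nonzero eigenvalues: up to an error tending to zero, it is described by one explicit inequality. In particular, the supremum of the $k$-th eigenvalue, $k\leq d$, is asymptotically $2^{k/d}$ times its value on the ball, and the supremum of the sum of the first $d$ eigenvalues is asymptotically $2/(e\log 2)$ times its value on the ball. This answers the high-dimensional forms of questions of He, Li, and Tang and of Li and Wang.
\end{abstract}

\maketitle

\section{Introduction}
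\subsection{Background}
Write $0=\mu_0(\Omega)<\mu_1(\Omega)\leq\mu_2(\Omega)\leq\cdots$ for the Neumann spectrum of a bounded Lipschitz domain $\Omega\subset\R^d$. Let $\B$ be the unit ball, let $\omega_d=|\B|$, and put
\[
 \muu_k(\Omega)=\Big(\frac{|\Omega|}{\omega_d}\Big)^{\frac2d}\mu_k(\Omega),\qquad \mu_k^*(d)=\sup_{\Omega\subset\R^d}\muu_k(\Omega).
\]
Finding $\mu_k^*(d)$ is one of the basic problems of spectral geometry. Szeg\H{o} \cite{Sze54} and Weinberger \cite{Wei56} showed that $\mu_1^*(d)=\mu_1(\B)$. Bucur and Henrot \cite{BH19}, following the planar work \cite{GNP09}, showed that $\mu_2^*(d)=2^{2/d}\mu_1(\B)$. For $k\geq3$, maximizers are known to exist in a relaxed class of densities \cite{BMO23}, and computations in the plane produce shapes with no apparent closed form \cite{AF12}. The standard estimate for general $k$ is Kr\"oger's inequality \cite{Kro92}
\begin{equation}\label{eq:Kroger}
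 \mu_k^*(d)\leq 4\pi^2\Big(\frac{d+2}{2}\cdot\frac{k}{\omega_d^2}\Big)^{\frac2d}.
\end{equation}
P\'olya's conjecture predicts that the factor $\frac{d+2}2$ can be deleted. See \cite{HJLW26} for recent progress on it, and \cite{Fil26} for comparisons between Neumann and Dirichlet eigenvalues in large dimensions. With or without that factor, the right-hand side of \eqref{eq:Kroger} is at least of order $d^2$, while $\mu_1(\B)\sim d$.

One may also ask which values several eigenvalues can take together. He, Li, and Tang \cite{HLT26} recently proved the conjecture of Ashbaugh and Benguria \cite{AB93} that the ball maximizes the harmonic mean of $\muu_1,\dots,\muu_d$. The ball does not maximize their sum in the plane, and \cite{HLT26} closes by asking for the sharp bound on that sum and for the extremal domains. Li and Wang \cite{LW26} proved stability estimates for the harmonic-mean inequality and found further constraints on the pair $(\muu_1,\muu_2)$ when $d=2$. They posed the problem of describing the set of all such pairs, which was also studied in \cite{AH11}.

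All of these questions concern the set of Neumann spectra of domains of given volume. We show that, as $d\to\infty$, the upper boundary of this set is formed by the spectra of Cartesian products of balls.

\subsection{Main results}
Our main theorem compares every eigenvalue of an arbitrary domain with the corresponding eigenvalue of a single product.

\begin{theorem}\label{thm:main}
For every $\varepsilon>0$ there is $d(\varepsilon)$ with the following property. If $d\geq d(\varepsilon)$ and $\Omega\subset\R^d$ is a bounded Lipschitz domain, then there is a Cartesian product $P\subset\R^d$ of Euclidean balls such that $|P|=|\Omega|$ and
\[
 \mu_k(\Omega)\leq(1+\varepsilon)\,\mu_k(P)\qquad\text{for every }k\geq1.
\]
The number of factors of $P$ is bounded in terms of $\varepsilon$ alone.
\end{theorem}

Thus any nonnegative functional of the Neumann spectrum that is nondecreasing and homogeneous of degree one is maximized, up to the factor $1+\varepsilon$, among products of balls. One ball does not suffice, even for a single eigenvalue. The next result locates the exceptional indices: they lie in the windows $k\approx t\,d^\ell/\ell!$ with $0<t\leq1$.

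\begin{theorem}\label{thm:single}
Let $k=k(d)\geq1$, and let $d\to\infty$ along a sequence on which $t_\ell=\lim \ell!\,k/d^\ell\in[0,\infty]$ exists for every integer $\ell\geq1$.
\begin{enumerate}
\item[(i)] If no $t_\ell$ lies in $(0,1]$, then $\mu_k^*(d)/\mu_k(\B)\to1$.
\item[(ii)] If some $t_\ell$ lies in $(0,1)$, then $\liminf\mu_k^*(d)/\mu_k(\B)>1$.
\end{enumerate}
\end{theorem}

For example, $\mu_k^*(d)\sim\ell d$ when $d^{\ell-1}\ll k\ll d^\ell$. If $\frac1d\log k\to g(\nu)$ with $\nu>0$, where
\[
 g(\nu)=(\nu+1)\log(\nu+1)-\nu\log\nu,
\]
then $\mu_k^*(d)\sim\nu(\nu+1)d^2$. For $k=e^{o(d)}$, both \eqref{eq:Kroger} and P\'olya's bound exceed $\mu_k^*(d)$ by a factor tending to infinity.

For the first $d$ eigenvalues we describe the whole joint image
\[
 \mathfrak I_d=\Big\{\frac{1}{\mu_1(\B)}\big(\muu_1(\Omega),\dots,\muu_d(\Omega)\big):\ \Omega\subset\R^d\text{ is a bounded Lipschitz domain}\Big\}.
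\]
For $0<y_1\leq\dots\leq y_d$, put $\widetilde y_i=y_i$ if $y_i\geq y_d/2$, and $\widetilde y_i=y_d$ otherwise. Define
\[
 \mathfrak K_d=\Big\{y\in\R^d:\ 0<y_1\leq\dots\leq y_d,\quad \prod_{i=1}^d\widetilde y_i\leq1\Big\}\subset(0,2]^d.
\]

\begin{theorem}\label{thm:image}
There is an absolute constant $C$ such that, for all large $d$, the Hausdorff distance between $\mathfrak I_d$ and $\mathfrak K_d$ in the maximum norm is at most $C\frac{\log\log d}{\log d}$.
\end{theorem}

\begin{corollary}\label{cor:sum}
As $d\to\infty$, uniformly for $1\leq k\leq d$,
\[
 \frac{\mu_k^*(d)}{\mu_1(\B)}=2^{k/d}+o(1),\qquad
 \sup_{\Omega\subset\R^d}\frac{\muu_1(\Omega)+\dots+\muu_d(\Omega)}{d\,\mu_1(\B)}=\frac{2}{e\log2}+o(1).
\]
The second limit is attained by products of two balls of dimensions $\lfloor sd\rfloor$ and $d-\lfloor sd\rfloor$, where $s=2-1/\log2$.
\end{corollary}

The large indices in Theorem \ref{thm:main} are treated by an inequality that holds in every dimension. Its simplest form is the following bound on the counting function $N_\Omega(\lambda)=\#\{k\geq0:\mu_k(\Omega)\leq\lambda\}$.

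\begin{proposition}\label{prop:explicit}
For every bounded Lipschitz domain $\Omega\subset\R^d$ and all real $\lambda>0$, $n>0$, $p>1$,
\[
 N_\Omega(\lambda)\geq\Big(1-\frac{2\pi e\,d\,n(n+1)}{\lambda|\Omega|^{2/d}}\Big)_+^{\frac p{p-1}}\big((n+1)^p-n^p\big)^{\frac d{p-1}}.
\]
\end{proposition}

The three theorems are asymptotic in the dimension. They do not identify exact maximizers, and the planar image problem of \cite{LW26} remains open.

\subsection{Proof strategy}
A high-dimensional product of balls behaves like an anisotropic Gaussian measure, and we read off the product attached to $\Omega$ from a covariance matrix. The covariance of $\Omega$ itself is useless when $\Omega$ has distant parts. We therefore pass first to a slowly varying weight on $\Omega$ that has almost the same spectrum and satisfies a concentration inequality. This uses the known link between eigenvalues and distances of sets \cite{GM83,CGY96}.

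For indices that are polynomial in $d$, the trial functions are the Appell polynomials of the weighted measure; see \cite{AT87} for these polynomials. Concentration makes them nearly orthogonal on a subspace of relatively small codimension. For larger indices we average over plane waves, as Kr\"oger did, with a Gaussian distribution of frequencies. The number of independent trial functions so obtained is controlled by a Schatten norm. We show that Gaussians are extremal for this norm by combining the rotation argument of Lieb \cite{Lie90} (see also \cite{GN14}) with an operator inequality of King \cite{Kin03}.

Theorem \ref{thm:image} needs one more observation. Jensen's inequality for the heat semigroup shows that eigenfunctions with eigenvalue well below $\mu_d/2$ carry almost none of the covariance. Such eigenvalues can be produced by small rooms and passages, but they do not help to raise the others.

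\subsection{Organization of the paper}
Section 2 contains the spectral estimates for products of balls and the construction of the weight. Sections 3 and 4 bound the counting function from below at bounded and at high energies. Theorems \ref{thm:main} and \ref{thm:single} are proved in Section 5. Section 6, which depends only on Section 2, proves Theorem \ref{thm:image} and Corollary \ref{cor:sum}.

\section{Preliminaries}

Unless stated otherwise, we scale $\Omega$ so that
\begin{equation}\label{eq:vol}
 |\Omega|=(2\pi e)^{d/2},
\end{equation}
and we write $\Lambda=\log d$. In Sections 2--5 we fix an integer $M\geq7$ and put $\eta=(\log2)/M<\frac1{10}$. The dimension is assumed large in terms of $M$ and of any other fixed parameters, such as a degree $\ell$ or an energy level $L$. Constants $c,C>0$ may depend on these parameters, but never on $d$ or $\Omega$. The Euclidean norm of a tensor is denoted by $|\cdot|$.

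\subsection{Balls and their products}
For $n\geq5$ and $a>0$, let $B(n,a)\subset\R^n$ be the ball of radius $\sqrt{n/a}$. By Stirling's formula,
\begin{equation}\label{eq:ballvol}
 \frac1{2\sqrt n}\Big(\frac{2\pi e}a\Big)^{\frac n2}\leq|B(n,a)|\leq\Big(\frac{2\pi e}a\Big)^{\frac n2}.
\end{equation}
The spherical harmonics of degree $\ell$ form a space of dimension $m_\ell=\binom{n+\ell-1}{n-1}-\binom{n+\ell-3}{n-1}$.

\begin{lemma}\label{lem:ball}
\textup{(a)} The lowest eigenvalue of $B(n,a)$ with angular degree $\ell$ lies between $a\ell(\ell+n-2)/n$ and $a\ell(\ell+n-2)/(n-2)$. The other eigenvalues with that degree are at least $a(n-4)/4$.

\textup{(b)} If $\lambda=a(n-2)\nu(\nu+1)$ with $\nu\geq0$, then $N_{B(n,a)}(\lambda)\leq4n\,e^{ng(\nu)}$.
\end{lemma}

\begin{proof}
Let $\rho=\sqrt{n/a}$. The first lower bound comes from the angular part of the energy and $|x|\leq\rho$. The upper bound comes from trial functions independent of $|x|$. For a fixed degree, the $(i+1)$-th Neumann eigenvalue is at least the $i$-th Dirichlet eigenvalue. After multiplication by $r^{(n-1)/2}$, the radial operator becomes $-\partial_r^2+V$ on $(0,\rho)$ with $V\geq(n-1)(n-3)/(4\rho^2)$. So that Dirichlet eigenvalue is at least $\pi^2i^2/\rho^2+a(n-4)/4$. This proves (a).

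By (a), only degrees $\ell\leq l:=\lfloor n\nu\rfloor$ contribute to (b). Each has at most $1+\rho\sqrt\lambda/\pi\leq n(\nu+1)\leq2(l+n)$ radial eigenvalues not exceeding $\lambda$. Finally,
\[
 \sum_{\ell\leq l}m_\ell\leq2\binom{l+n-1}{n-1}=\frac{2n}{l+n}\binom{l+n}{n}\leq\frac{2n}{l+n}\,e^{ng(\nu)}.\qedhere
\]
\end{proof}

In particular, under \eqref{eq:vol} and uniformly in $k$,
\begin{equation}\label{eq:scale}
 \muu_k(\Omega)/\mu_1(\B)=\big(1+O(\Lambda/d)\big)\mu_k(\Omega).
\end{equation}

Call $P=\prod_jB(d_j,a_j)\subset\R^d$ \emph{admissible} if it has at most $M+1$ factors, $d_j\geq\sqrt d/2$, and $a_j\in[\frac12,4]$. Its \emph{frequency vector} $\w\in\R^d$ lists each $a_j$ exactly $d_j$ times. For $\w\in(0,\infty)^d$, set
\begin{equation}\label{eq:Sigma}
 \Sigma_\w(\lambda)=\max\Big\{\sum_{i=1}^dg(\nu_i):\ \nu_i\geq0,\ \sum_{i=1}^dw_i\nu_i(\nu_i+1)\leq\lambda\Big\}.
\end{equation}
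This quantity is nonincreasing in each $w_i$.

\begin{lemma}\label{lem:product}
Fix $L>0$. For large $d$, every admissible product satisfies
\begin{align}
 N_P(\lambda)&\leq\#\{\alpha\in\N_0^d:\ \alpha\cdot\w\leq e^\eta\lambda\}&&(0\leq\lambda\leq L),\label{eq:Plow}\\
 N_P(\lambda)&\leq d^{M+2}\exp\Sigma_\w(e^{2\eta}\lambda)&&(\lambda>0).\label{eq:Phigh}
\end{align}
\end{lemma}

\begin{proof}
The eigenvalues of $P$ are the sums of eigenvalues of its factors. Since $m_\ell$ is at most the number of monomials of degree $\ell$, Lemma \ref{lem:ball}(a) gives \eqref{eq:Plow}. For \eqref{eq:Phigh}, round each summand up to a multiple of $\eta\lambda/(M+1)$. There are at most $C$ rounded tuples, and each has sum at most $(1+\eta)\lambda$. By Lemma \ref{lem:ball}(b), each accounts for at most $(4d)^{M+1}\exp\Sigma_\w(e^{2\eta}\lambda)$ eigenvalues.
\end{proof}

\subsection{A concentrated weight}
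For a Lipschitz function $\phi\geq0$ on $\R^d$, put
\[
 Z_\phi=\int_\Omega e^{-2\phi}\,dx,\qquad d\PP_\phi=Z_\phi^{-1}e^{-2\phi}1_\Omega\,dx,
\]
and let $\E$ denote expectation under $\PP_\phi$. Let $\mu_k(\phi)$ and $N_\phi$ be the eigenvalues and the counting function of the quotient $\E|\nabla u|^2/\E|u|^2$ on $H^1(\Omega)$. The substitution $u\mapsto e^{-\phi}u$ and the min--max principle give
\begin{equation}\label{eq:transfer}
 \big|\sqrt{\mu_k(\phi)}-\sqrt{\mu_k(\Omega)}\big|\leq\Lip\phi\qquad(k\geq0).
\end{equation}
From now on,
\[
 \delta=e^{-\Lambda^2},\qquad R=4\Lambda^7.
\]
We say that $\phi$ is \emph{concentrating} if $\Lip\phi\leq2/\Lambda$, $Z_\phi\geq e^{-2\Lambda^4}|\Omega|$, and any two sets of $\PP_\phi$-measure at least $\delta$ are at distance less than $R$.

\begin{lemma}\label{lem:tree}
For large $d$, either a concentrating function exists or $N_\Omega(\frac12)\geq2^{\Lambda^2}$.
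\end{lemma}

\begin{proof}
Suppose that none exists. We build a binary tree of functions of depth $n=\lceil\Lambda^2\rceil$, with root $0$, in which every function at depth $j$ satisfies $\Lip\phi\leq j\Lambda^{-3}$ and $Z_\phi\geq\delta^j|\Omega|$. Such a function is not concentrating, so there are sets $A_0,A_1$ with $\PP_\phi(A_i)\geq\delta$ and $\dist(A_0,A_1)\geq R$. Its children $\phi_i=\phi+\Lambda^{-3}\dist(\cdot,A_i)$ satisfy the required bounds, and $\phi_0+\phi_1\geq4\Lambda^4$ everywhere.

The functions increase down the tree. Hence the $2^n$ functions $\chi=(e^{-\phi}-e^{-2\Lambda^4})_+$ attached to the leaves are positive on pairwise disjoint sets. In $L^2(\Omega)$ we have $\|e^{-\phi}\|\geq e^{-\Lambda^4}|\Omega|^{1/2}$, so $\|\chi\|\geq\frac12\|e^{-\phi}\|$. Also $\|\nabla\chi\|\leq\frac2\Lambda\|e^{-\phi}\|$. Thus $N_\Omega(16/\Lambda^2)\geq2^n$.
\end{proof}

Let $\phi$ be concentrating. Each coordinate is within $R$ of its median with probability at least $1-2\delta$. Let $K$ be the closed cube of side $2R$ centered at the vector of medians, and let $Y$ be the nearest-point projection onto $K$. After a rigid motion applied to all these objects, we may assume that
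\begin{equation}\label{eq:Y}
 \E Y=0,\quad \E YY^T=\operatorname{diag}(c_1,\dots,c_d),\quad |Y|\leq2R\sqrt d,\quad \PP_\phi\big(Y(x)\neq x\big)\leq2d\delta.
\end{equation}
The map $Y$ is $1$-Lipschitz, and every $c_i$ is positive. Estimates like (a) below are familiar under Sobolev-type inequalities; compare \cite{AW15}.

\begin{lemma}\label{lem:conc}
Fix $\ell\geq2$. For large $d$, the following hold.
\begin{enumerate}
\item[(a)] $\Var f(Y)\leq C\sum_{j=1}^\ell R^{2j}\,\E|(\nabla^jf)(Y)|^2$ for every polynomial $f$ of degree at most $\ell$.
\item[(b)] $c_i\leq CR^2$, and $\Var\langle TY,Y\rangle\leq CR^4|T|^2$ for every matrix $T$.
\item[(c)] $\sum_i\log c_i\geq-5\Lambda^4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Subtract a constant so that $f(Y)$ has median zero. Let $A$ be the set of points of $K$ where $f\leq0$ and $|\nabla^jf|^2\leq4\ell\,\E|(\nabla^jf)(Y)|^2$ for all $1\leq j\leq\ell$. By Markov's inequality, $\PP_\phi(Y\in A)\geq\frac14$. Hence $\PP_\phi(\dist(Y,A)\geq R)<\delta$, and
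\[
 \E\dist(Y,A)^{2j}\leq R^{2j}\big(1+\delta(4d)^j\big)\leq2R^{2j}.
\]
Taylor's formula at a point of $A$ nearest to $Y$ now bounds $\E f(Y)_+^2$ by the right-hand side of (a). The same argument applies to $-f$. Part (b) is (a) for linear and then for quadratic functions.

For (c), let $\mathcal E=\{x:\sum x_i^2/c_i\leq d+1\}$. By Markov's inequality, \eqref{eq:Y}, and \eqref{eq:ballvol},
\[
 \frac1{2d}\leq\frac1{d+1}-2d\delta\leq\PP_\phi(\mathcal E)\leq\frac{|\mathcal E|}{Z_\phi}\leq2e^{2\Lambda^4}\prod_i\sqrt{c_i}.\qedhere
\]
\end{proof}

\section{Counting eigenvalues at bounded energies}

The Gaussian measure with variances $c_i$ has the eigenvalues $\sum_i\alpha_i/c_i$, $\alpha\in\N_0^d$. Here we show that, degree by degree, a concentrated weight has almost as many eigenvalues below a slightly higher level.

\begin{lemma}\label{lem:low}
Fix $\ell\geq1$. Let $\phi$ be concentrating, and let $J$ be a set of $n\geq1$ indices with $c_i\geq\frac14$. For large $d$ and all $\lambda>0$,
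\[
 N_\phi(e^\eta\lambda)\geq\#\Big\{\alpha\in\N_0^J:\ \sum_{i\in J}\alpha_i=\ell,\ \sum_{i\in J}\frac{\alpha_i}{c_i}\leq\lambda\Big\}-CR^{4\ell}n^{\ell-1}.
\]
\end{lemma}

\begin{proof}
The vector $W=(Y_i/\sqrt{c_i})_{i\in J}$ is bounded, has mean zero and identity covariance, and satisfies Lemma \ref{lem:conc}(a) with a larger constant. Let $\kappa(z)=\log\E e^{z\cdot W}$, and let $\kappa_j=\nabla^j\kappa(0)$ be the cumulant tensors. Define the symmetric Appell tensors $A_j(v)$ by
\[
 e^{z\cdot v-\kappa(z)}=\sum_{j\geq0}\frac1{j!}\langle A_j(v),z^{\otimes j}\rangle.
\]
For a symmetric $j$-tensor $T$, put $f_T=\langle T,A_j\rangle$ and $T_i=T(e_i,\cdot)$. For $j\geq1$ the definition gives $\E f_T(W)=0$ and $\partial_if_T=jf_{T_i}$. So Lemma \ref{lem:conc}(a) and induction on $j$ yield
\[
 \E f_T(W)^2\leq CR^{2j}|T|^2\qquad(j\leq2\ell).
\]
Expanding the identity $\partial_i\kappa(z)=\E[W_ie^{z\cdot W-\kappa(z)}]$, we find $\langle\kappa_{j+1}(e_i,\cdot),T\rangle=\E[W_if_T(W)]$. By the Cauchy--Schwarz inequality and summation over $i$,
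\begin{equation}\label{eq:cumulant}
 |\kappa_{j+1}|^2\leq CR^{2j}n\qquad(1\leq j\leq2\ell).
\end{equation}
The point of \eqref{eq:cumulant} is that $n$ appears only to the first power.

Next, compare the terms of bidegree $(j,j)$ in
\[
 \E\big[e^{z\cdot W-\kappa(z)}e^{z'\cdot W-\kappa(z')}\big]
 =\exp\sum_{r,s\geq1}\frac{\langle\kappa_{r+s},z^{\otimes r}\otimes z'^{\otimes s}\rangle}{r!\,s!}.
\]
On the right, one term is $(z\cdot z')^j/j!$. Every other term is a product of at most $j-1$ cumulants of total order $2j$. Hence, for $1\leq j\leq\ell$,
\[
 \E f_T(W)^2=j!\,\langle T,(I+\mathcal R_j)T\rangle,\qquad\|\mathcal R_j\|_{\mathrm{HS}}^2\leq CR^{4j}n^{j-1},
\]
with $\mathcal R_j$ symmetric. We also put $\mathcal R_0=0$. Let $V_j$ be the spectral subspace of $\mathcal R_j$ for the interval $[-\eta/3,\eta/3]$. Its codimension is at most $9\eta^{-2}\|\mathcal R_j\|_{\mathrm{HS}}^2$. Therefore
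\[
 V=\{T\in V_\ell:\ T_i\in V_{\ell-1}\text{ for all }i\in J\}
\]
has codimension at most $CR^{4\ell}n^{\ell-1}$ among the symmetric $\ell$-tensors.

For $T\in V$, consider $u=f_T(W)$ as a function on $\Omega$. Since $Y$ is $1$-Lipschitz,
\[
 \E u^2\geq\Big(1-\frac\eta3\Big)\ell!\,|T|^2,\qquad
 \E|\nabla u|^2\leq\Big(1+\frac\eta3\Big)\ell!\cdot\ell\sum_{i\in J}\frac{|T_i|^2}{c_i}.
\]
The form $\ell\sum_i|T_i|^2/c_i$ is diagonal in the basis of symmetrized monomials, with eigenvalues $\sum_i\alpha_i/c_i$. Intersect $V$ with the span of the monomials whose eigenvalue is at most $\lambda$. On this space the Rayleigh quotient of $u$ is at most $e^\eta\lambda$, and the min--max principle gives the result.
\end{proof}

\section{Counting eigenvalues at high energies}

Fix $p>1$, let $p'=p/(p-1)$, and let $\|\cdot\|_p$ denote the Schatten norm of an operator. For $n>0$, write $n=(e^{2y}-1)^{-1}$, so that $n(n+1)=(2\sinh y)^{-2}$. The R\'enyi entropy of the geometric distribution with mean $n$ is
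\[
 S_p(n)=\frac{\log\big((n+1)^p-n^p\big)}{p-1}=\frac{\log(2\sinh py)-p\log(2\sinh y)}{p-1},
\]
and its Shannon entropy is $g(n)$. The derivative of $S_p$ with respect to $\log\sqrt{n(n+1)}$ is
\[
 \beta(n)=p'\Big(1-\frac{\tanh y}{\tanh py}\Big)\in(0,1).
\]
The quotient $\tanh y/\tanh py$ has logarithmic derivative $2/\sinh2y-2p/\sinh2py>0$. Thus $\beta$ increases with $n$, and $S_p$ is a convex function of $\log\sqrt{n(n+1)}$.

\subsection{A Gaussian extremal problem}
For $t>0$, let $\gamma_t$ be the centered Gaussian measure on $\R$ with variance $t$. Let $\Gamma_t(x)$ be the projection in $L^2(\gamma_t)$ onto the unit vector $\xi\mapsto e^{i\xi x}$. For $b>0$ and $q>1$, define
\[
 \MM_{t,b}f=\int_\R f(x)e^{-bx^2/2}\,\Gamma_t(x)\,dx,\qquad
 C_{t,b}=\sup\big\{\|\MM_{t,b}f\|_p:\ f\geq0,\ \|f\|_{L^q}=1\big\}.
\]

\begin{lemma}\label{lem:gauss}
\textup{(a)} If $\MM=\bigotimes_{i=1}^d\MM_{t_i,b_i}$ and $0\leq F\in L^q(\R^d)$, then $\|\MM F\|_p\leq\|F\|_{L^q}\prod_iC_{t_i,b_i}$.

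\textup{(b)} The supremum $C_{t,b}$ is attained by a centered Gaussian function.
\end{lemma}

\begin{proof}
We first recall, with proof, the inequality of King \cite{Kin03}. If $B(x)\geq0$ is an integrable family of trace-class operators, then
\begin{equation}\label{eq:King}
 \Big\|\int\Gamma_t(x)\otimes B(x)\,dx\Big\|_p\leq\Big\|\int\|B(x)\|_p\,\Gamma_t(x)\,dx\Big\|_p.
\end{equation}
Define $V:L^2(\gamma_t)\to L^2(\R)$ by $Vh(x)=\|B(x)\|_p^{1/2}\int h(\xi)e^{-i\xi x}d\gamma_t(\xi)$. Let $\mathbf B$ be multiplication by $B(x)/\|B(x)\|_p$, taken to be zero where $B(x)=0$. The operators in \eqref{eq:King} are $(V\otimes I)^*\mathbf B(V\otimes I)$ and $V^*V$. The Lieb--Thirring inequality \cite{LT76} states that $\Tr(\mathbf B^{1/2}\mathbf A\mathbf B^{1/2})^p\leq\Tr(\mathbf B^{p/2}\mathbf A^p\mathbf B^{p/2})$ for nonnegative operators. Take $\mathbf A=VV^*\otimes I$. Each fiber of $\mathbf B^p$ has trace at most one, so the last trace is at most $\Tr(VV^*)^p$. This proves \eqref{eq:King}.

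Write $\MM=\MM_{t_1,b_1}\otimes\MM'$, and suppose that (a) holds for $\MM'$ with constant $C'$. By \eqref{eq:King} and the monotonicity of $\|\cdot\|_p$ on nonnegative operators,
\begin{equation}\label{eq:marginal}
 \|\MM F\|_p\leq C'\|\MM_{t_1,b_1}f_1\|_p,\qquad f_1(x)=\|F(x,\cdot)\|_{L^q}.
\end{equation}
Part (a) follows by induction.

The kernel of $\MM_{t,b}$ is an $L^{q'}$ function with values in the Schatten class, so it can be approximated by simple functions. Hence $\MM_{t,b}$ is compact, and a maximizer $f$ exists. Moreover, a weak limit of maximizers is a maximizer of norm one, so the set of maximizers is compact in $L^q$. Choose $D\geq0$ with $\|D\|_{p'}=1$ and $\Tr(D\MM_{t,b}f)=C_{t,b}$. Then $f$ maximizes the integral against $e^{-bx^2/2}\Tr(D\Gamma_t(x))$ among nonnegative unit vectors. By the equality case of H\"older's inequality, the probability density $f^q$ has Gaussian decay.

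Let $F(x,x')=f\big(\frac{x+x'}{\sqrt2}\big)f\big(\frac{x'-x}{\sqrt2}\big)$. A rotation of $F$ conjugates $(\MM_{t,b}\otimes\MM_{t,b})F$ by a unitary operator. So \eqref{eq:marginal} gives
\[
 C_{t,b}^2=\|(\MM_{t,b}\otimes\MM_{t,b})F\|_p\leq C_{t,b}\|\MM_{t,b}f_1\|_p,
\]
and $f_1$ is also a maximizer. Now $f_1^q$ is the density of $(X-X')/\sqrt2$, where $X,X'$ are independent with density $f^q$. Iterate this construction. By the central limit theorem and the compactness of the set of maximizers, some maximizer is a centered Gaussian.
\end{proof}

\subsection{The counting inequality}
The following statement holds in every dimension and does not use \eqref{eq:vol}.

\begin{proposition}\label{prop:count}
Let $\phi\geq0$ be Lipschitz, let $G\subset\Omega$ be measurable, and let $\lambda,w_i,n_i>0$. Put $\beta_i=\beta(n_i)$ and $\bar\beta=\max_i\beta_i$, and suppose that
\[
 \vartheta:=\PP_\phi(G)-\frac1\lambda\sum_iw_in_i(n_i+1)>0.
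\]
Then
\[
 \log N_\phi(\lambda)\geq\sum_iS_p(n_i)+p'\log\vartheta+\bar\beta\log\frac{Z_\phi}{\prod_i\sqrt{2\pi e/w_i}}-\frac12\sup_{x\in G}\sum_i(\bar\beta-\beta_i)(w_ix_i^2-1).
\]
\end{proposition}

\begin{proof}
By continuity we may replace $\bar\beta$ by a number in $(\max_i\beta_i,1)$. Define $q$, $t_i$, and $b_i$ by
\[
 q'=p'/\bar\beta,\qquad t_i=w_in_i(n_i+1),\qquad p'b_i=(\bar\beta-\beta_i)w_i.
\]

We first bound $C_{t_i,b_i}$. By Lemma \ref{lem:gauss}(b), it suffices to consider $f=\rho_\sigma e^{b_ix^2/2}$, where $\rho_\sigma$ is the centered Gaussian density with variance $\sigma^2$. The nonzero eigenvalues of $\MM_{t_i,b_i}f$ are those of the kernel $\sqrt{\rho_\sigma(x)\rho_\sigma(x')}\,e^{-t_i(x-x')^2/2}$. By Mehler's formula they form a geometric distribution, say with mean $n$. The sum of their squares is $(2n+1)^{-1}=(1+4t_i\sigma^2)^{-1/2}$, so $n(n+1)=t_i\sigma^2$. Thus $p'\log\|\MM_{t_i,b_i}f\|_p=-S_p(n)$. Jensen's inequality for the measure $\rho_\sigma dx$ gives
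\[
 \log\|f\|_{L^q}\geq-\frac1{2q'}\log(2\pi e\sigma^2)+\frac{b_i\sigma^2}2.
\]
Hence $p'\log C_{t_i,b_i}$ is at most the supremum over $\sigma$ of
\[
 -S_p(n)+\frac{\bar\beta}2\log(2\pi e\sigma^2)-\frac12(\bar\beta-\beta_i)w_i\sigma^2.
\]
This expression is concave in $\log\sigma$ and is stationary at $\sigma^2=1/w_i$, where $n=n_i$. Therefore
\begin{equation}\label{eq:Ctb}
 p'\log C_{t_i,b_i}\leq-S_p(n_i)+\frac{\bar\beta}2\log\frac{2\pi e}{w_i}-\frac12(\bar\beta-\beta_i).
\end{equation}

Let $N=N_\phi(\lambda)$, and let $\psi_0,\dots,\psi_{N-1}$ be the corresponding real orthonormal eigenfunctions in $L^2(\PP_\phi)$. The plane wave $e^{i\xi\cdot x}$ has norm one and energy $|\xi|^2$, so
\[
 \sum_{j<N}\big|\E[\psi_je^{i\xi\cdot x}]\big|^2\geq1-|\xi|^2/\lambda.
\]
Integrate this against $\gamma=\bigotimes_i\gamma_{t_i}$. Let $\Phi(x)\in L^2(\gamma)$ be the function $\xi\mapsto e^{i\xi\cdot x}$, and let $\Pi$ be the projection onto the span of the $N$ vectors $\E[\psi_j\Phi]$. Bessel's inequality gives
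\[
 1-\frac1\lambda\sum_it_i\leq\sum_{j<N}\|\E[\psi_j\Pi\Phi]\|^2\leq\E\|\Pi\Phi\|^2.
\]
Let $\rho$ be the density of $\PP_\phi$, and put $F=\rho1_Ge^{\sum b_ix_i^2/2}$. With $\MM$ as in Lemma \ref{lem:gauss}(a), we obtain
\[
 \vartheta\leq\E\big[1_G\|\Pi\Phi\|^2\big]=\Tr(\Pi\MM F)\leq N^{1/p'}\|F\|_{L^q}\prod_iC_{t_i,b_i}.
\]
Since $\rho\leq1/Z_\phi$, we have $\|F\|_{L^q}\leq Z_\phi^{-1/q'}\sup_Ge^{\sum b_ix_i^2/2}$. Take logarithms and use \eqref{eq:Ctb}.
\end{proof}

Proposition \ref{prop:explicit} is the case $\phi=0$, $G=\Omega$, $n_i=n$, and $w_i=2\pi e|\Omega|^{-2/d}$. We now choose the parameters to match \eqref{eq:Phigh}.

\begin{lemma}\label{lem:high}
There is $L=L(M)\geq1$ such that the following holds for large $d$. Let $I_0,\dots,I_M$ partition $\{1,\dots,d\}$, with cardinalities $d_j\geq0$, and let $w_i=a_j$ on $I_j$, where $\frac12\leq a_0\leq\dots\leq a_M\leq4$. Suppose that
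\[
 d_0\geq\eta d,\qquad\sum_i\log w_i\geq\eta d,\qquad Z_\phi\geq e^{-2\Lambda^4}|\Omega|,
\]
and that the set
\[
 G=\Big\{x\in\Omega:\ a_j\sum_{i\in I_j}x_i^2\leq d_j+d^{3/4}\text{ for }1\leq j\leq M\Big\}
\]
satisfies $\PP_\phi(G)\geq1-\eta/4$. Then $N_\phi(e^{6\eta}\lambda)\geq d^{M+2}\exp\Sigma_\w(\lambda)$ for all $\lambda\geq L$.
\end{lemma}

\begin{proof}
Let $(\nu_i)$ attain the maximum in \eqref{eq:Sigma}. The constraint is active, and all $\nu_i$ are positive because $g'(0+)=\infty$. The Lagrange condition says that $\log(1+1/\nu_i)/(2\nu_i+1)$ is proportional to $w_i$. So $\nu_i$ takes its largest value $\bar\nu$ at every $i\in I_0$. From $L\leq4d\bar\nu(\bar\nu+1)$ we get $\bar\nu\geq L/(8d)$. Put $\nu_i'=e^\eta\nu_i$. Since $\nu g'(\nu)=\nu\log(1+1/\nu)$ is increasing,
\begin{equation}\label{eq:gain}
 \sum_ig(\nu_i')\geq\Sigma_\w(\lambda)+\eta d_0\,\bar\nu g'(\bar\nu)\geq\Sigma_\w(\lambda)+\frac{\eta^2L}{16}\Lambda.
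\end{equation}

Take $p=1+\eta/\Lambda$. Write $\nu_i'=(e^{2py_i}-1)^{-1}$, and put $n_i=(e^{2y_i}-1)^{-1}$. The geometric distributions $\pi$ and $\pi'$ with means $n_i$ and $\nu_i'$ satisfy $\pi'\propto\pi^p$. By Gibbs' inequality,
\[
 \log\sum\pi^p=\sum\pi'\log(\pi^p/\pi')\leq(p-1)\sum\pi'\log\pi',
\]
that is, $S_p(n_i)\geq g(\nu_i')$. If $y_i\leq\Lambda/2$, then $\coth y\leq1+1/y$ gives
\[
 \frac{n_i(n_i+1)}{\nu_i'(\nu_i'+1)}=\frac{\sinh^2py_i}{\sinh^2y_i}\leq p^2e^{2(p-1)y_i}\leq e^{2\eta}.
\]
If $y_i>\Lambda/2$, then $n_i(n_i+1)\leq2/d$. Hence $\sum_iw_in_i(n_i+1)\leq e^{4\eta}\lambda+8\leq e^{5\eta}\lambda$, provided that $L\geq8/\eta$.

Apply Proposition \ref{prop:count} at the level $e^{6\eta}\lambda$. We have $\vartheta\geq1-\eta/4-e^{-\eta}\geq\eta/4$ and $p'\leq2\Lambda/\eta$. Since $\beta_i=\bar\beta$ on $I_0$, the last two terms in that proposition add up to at least
\[
 \bar\beta\big(\tfrac12\eta d-2\Lambda^4-\tfrac12Md^{3/4}\big)\geq0.
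\]
Together with \eqref{eq:gain}, this gives
\[
 \log N_\phi(e^{6\eta}\lambda)\geq\Sigma_\w(\lambda)+\Big(\frac{\eta^2L}{16}-\frac2\eta\log\frac4\eta\Big)\Lambda.
\]
Choose $L$ so that the coefficient of $\Lambda$ is at least $M+2$.
\end{proof}

\section{Domination by products of balls}

We now combine the two counting estimates. Throughout, $L$ is the number from Lemma \ref{lem:high}.

\subsection{The whole spectrum}
\begin{proposition}\label{prop:main}
For large $d$ and every $\Omega$ satisfying \eqref{eq:vol}, there is an admissible product $P$, with frequency vector $\w'$, such that $\sum_i\log w_i'\leq3\eta d$ and
\begin{equation}\label{eq:dom}
 N_P(\lambda)\leq N_\Omega(e^{9\eta}\lambda)\qquad(\lambda\geq0).
\end{equation}
One factor of $P$ is a ball $B(n,a)$ with $n\geq\eta d/2$ and $a\leq e^{2\eta}$.
\end{proposition}

\begin{proof}
We first try $P_0=B(d,e^\eta)$. Lemma \ref{lem:high}, with $\phi=0$ and $I_0=\{1,\dots,d\}$, and \eqref{eq:Phigh} show that every $\Omega$ satisfies
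\begin{equation}\label{eq:ballhigh}
 N_{P_0}(\lambda)\leq N_\Omega(e^{8\eta}\lambda)\qquad(\lambda\geq L).
\end{equation}
For $\lambda\leq L$, \eqref{eq:Plow} gives $N_{P_0}(\lambda)\leq(d+1)^{\lfloor\lambda\rfloor}$. If there is no concentrating function, then $P=P_0$ works by Lemma \ref{lem:tree}.

So let $\phi$ be concentrating. By \eqref{eq:transfer},
\begin{equation}\label{eq:back}
 N_\phi(\lambda)\leq N_\Omega(e^\eta\lambda)\qquad(\lambda\geq\tfrac14).
\end{equation}
Suppose that $c_i>4$ for at least $d^{3/4}$ indices. For $1\leq\lambda\leq L$, apply Lemma \ref{lem:low} to these indices with $\ell=2\lfloor\lambda\rfloor$. It gives $N_\phi(e^\eta\lambda/2)\geq c\,d^{3\lfloor\lambda\rfloor/2}\geq N_{P_0}(\lambda)$, so $P=P_0$ works again. We assume from now on that fewer than $d^{3/4}$ of the $c_i$ exceed $4$.

\smallskip
\emph{Choice of the product.} For $a>0$, let $v_i$ be the point of $[a,2a]$ nearest to $1/c_i$. By continuity, choose $a$ so that $\sum_i\log v_i=2\eta d$. Then $\frac12\leq a\leq e^{2\eta}$. Put $a_j=ae^{j\eta}$ for $0\leq j\leq M$, so that $a_M=2a$. Let
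\[
 I_j=\{i:\ a_j\leq v_i<e^\eta a_j\},\qquad d_j=|I_j|,\qquad w_i=a_j\ \text{ for }i\in I_j.
\]
Then $\eta d\leq\sum_i\log w_i\leq2\eta d$, and
\begin{equation}\label{eq:twoside}
 1/c_i\leq e^\eta w_i\quad(i\notin I_M),\qquad c_i\leq1/w_i\quad(i\notin I_0).
\end{equation}
We have $\log v_i\leq-\log c_i+(\log ac_i)_+$, and the last term vanishes outside $I_0$. So Lemma \ref{lem:conc}(b),(c) give
\[
 2\eta d\leq5\Lambda^4+d^{3/4}\Lambda+d_0\log(4a).
\]
Since $\log(4a)<1.6$, it follows that $d_0\geq\eta d$.

For $j<M$, put $d_j'=\lfloor(1-\eta)d_j\rfloor$ if $d_j\geq\sqrt d$, and $d_j'=0$ otherwise. Put $d_M'=d-\sum_{j<M}d_j'\geq\eta d$, and define
\[
 P=\prod_{j:\,d_j'>0}B(d_j',a_j).
\]
This product is admissible, and $d_0'\geq\eta d/2$. Its frequency vector $\w'$ arises from $\w$ by raising at most $\eta d+M(\sqrt d+1)$ entries to $2a$. Hence $\sum_i\log w_i'\leq3\eta d$.

\smallskip
\emph{High energies.} For $j\geq1$, the variable $a_j\sum_{i\in I_j}Y_i^2$ has mean at most $d_j$ by \eqref{eq:twoside}, and variance at most $CR^4d$. By Chebyshev's inequality and \eqref{eq:Y}, the set $G$ of Lemma \ref{lem:high} has measure $1-o(1)$. For $\lambda\geq L$ we conclude that
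\[
 N_P(\lambda)\leq d^{M+2}\exp\Sigma_{\w'}(e^{2\eta}\lambda)\leq d^{M+2}\exp\Sigma_{\w}(e^{2\eta}\lambda)\leq N_\phi(e^{8\eta}\lambda).
\]

\smallskip
\emph{Bounded energies.} Let $\lambda\leq L$ and $\ell=\lfloor e^\eta\lambda/a\rfloor$. If $\ell=0$, then $N_P(\lambda)=1$ and \eqref{eq:dom} is trivial. Let $\ell\geq1$. The multi-indices counted in \eqref{eq:Plow} have degree at most $\ell$. Those of degree exactly $\ell$ involve no coordinate of frequency $2a$, because $(\ell+1)a>e^\eta\lambda$. Put
\[
 Q=\sum_{(\ell_j)}\ \prod_{j<M}\binom{d_j+\ell_j-1}{\ell_j},
\]
where the sum runs over the nonnegative integer tuples with $\sum_{j<M}\ell_j=\ell$ and $\sum_{j<M}\ell_ja_j\leq e^\eta\lambda$. Replacing $d_j$ by $d_j'$ multiplies each term by at most $1-\eta$. Hence
\[
 N_P(\lambda)\leq(1-\eta)Q+Cd^{\ell-1}.
\]
On the other hand, Lemma \ref{lem:low} with $J=I_0\cup\dots\cup I_{M-1}$ and \eqref{eq:twoside} give
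\[
 N_\phi(e^{3\eta}\lambda)\geq Q-CR^{4\ell}d^{\ell-1}.
\]
The tuple with $\ell_0=\ell$ shows that $Q\geq c\,d^\ell$. Therefore $N_P(\lambda)\leq N_\phi(e^{3\eta}\lambda)$ for large $d$.

In both ranges, \eqref{eq:dom} now follows from \eqref{eq:back}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Taking $\lambda=\mu_k(P)$ in \eqref{eq:dom} gives $\mu_k(\Omega)\leq e^{9\eta}\mu_k(P)$. By \eqref{eq:ballvol}, $|P|^{2/d}\geq e^{-4\eta}|\Omega|^{2/d}$ for large $d$. Thus $\muu_k(\Omega)\leq e^{13\eta}\muu_k(P)$ for all $k$. Choose $M$ with $e^{13\eta}\leq1+\varepsilon$, and dilate $P$.
\end{proof}

\subsection{Individual eigenvalues}
\begin{proof}[Proof of Theorem \ref{thm:single}]
(i) Suppose first that every $t_\ell$ exceeds $1$. Then $k\geq(d+1)^L\geq N_{P_0}(L)$ for large $d$, so $\mu_k(P_0)>L$. By \eqref{eq:ballhigh} and \eqref{eq:ballvol}, $\muu_k(\Omega)\leq e^{10\eta}\mu_k(\B)$ for all $\Omega$.

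Otherwise, let $\ell$ be the first index with $t_\ell=0$. Then $k\geq\binom{d+\ell-1}{\ell-1}$ for large $d$, so $\mu_k(B(d,1))\geq e^{-\eta}\ell$ by \eqref{eq:Plow}. By Lemma \ref{lem:ball}(a), the distinguished factor in Proposition \ref{prop:main} has at least $c\,d^\ell>k$ eigenvalues below $e^{3\eta}\ell$. Hence $\mu_k(\Omega)\leq e^{12\eta}\ell$ for all $\Omega$ satisfying \eqref{eq:vol}. In both cases we let $M\to\infty$.

(ii) Lemma \ref{lem:ball}(a) gives $\mu_k(B(d,1))\leq\ell+o(1)$. Choose $s\in(0,1)$ with $1-(1-s)^\ell<t_\ell$. Put $\lambda_*=\ell(1+1/\ell)^s$, $n=\lfloor sd\rfloor$, and
\[
 P=B\Big(n,\frac{\lambda_*}{\ell+1}\Big)\times B\Big(d-n,\frac{\lambda_*}\ell\Big).
\]
Then $|P|^{2/d}\to2\pi e$. A multi-index with $\alpha\cdot\w<\lambda_*$ either has degree less than $\ell$, or has degree $\ell$ and involves the first factor. There are $(1-(1-s)^\ell+o(1))d^\ell/\ell!<k$ of these. By \eqref{eq:Plow}, with $\eta$ arbitrarily small, $\liminf\mu_k(P)\geq\lambda_*>\ell$.
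\end{proof}

\section{The \texorpdfstring{$(\muu_1,\dots,\muu_d)$}{(mu1,...,mud)}-image}

We prove the two approximate inclusions in Theorem \ref{thm:image} separately. All constants in this section are absolute. By \eqref{eq:scale}, we may work with the eigenvalues of domains normalized by \eqref{eq:vol}.

\subsection{The constraint}
If $\mu_d(\Omega)\leq1$, then $(\mu_1(\Omega),\dots,\mu_d(\Omega))\in\mathfrak K_d$. Otherwise $N_\Omega(\frac12)\leq d$, and Lemma \ref{lem:tree} provides a concentrating $\phi$. Let $H$ be the weighted Neumann operator on $L^2(\PP_\phi)$, with eigenvalues $y_k=\mu_k(\phi)$ and real orthonormal eigenfunctions $\psi_k$. Put
\[
 \zeta=\frac{16\log\Lambda}{\Lambda},\qquad b=\Big(\frac12-\zeta\Big)y_d,
\]
and let $\Pi$ be the spectral projection of $H$ for $[0,b)$.

\begin{lemma}\label{lem:half}
For large $d$, $\ \sum_i\E(\Pi Y_i)^2\leq d/\Lambda$.
\end{lemma}

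\begin{proof}
The operator $e^{-tH}$ preserves positivity and constants. So there is a probability measure on $\Omega\times\Omega$ under which $u(x)v(x')$ has mean $\langle u,e^{-tH}v\rangle$. Jensen's inequality for the function $Y(x)\cdot Y(x')$ gives
\[
 \Big(\sum_i\langle Y_i,e^{-tH}Y_i\rangle\Big)^2\leq\sum_{i,j}\langle Y_iY_j,e^{-tH}(Y_iY_j)\rangle\leq\sum_{k=0}^{d-1}\big|\E[\psi_kYY^T]\big|^2+e^{-ty_d}\,\E|Y|^4.
\]
By Lemma \ref{lem:conc}(b), the term $k=0$ is $\sum c_i^2\leq CR^4d$. For $k\geq1$ the function $\psi_k$ has mean zero, so the same lemma and duality give $|\E[\psi_kYY^T]|^2\leq CR^4$. Also $\E|Y|^4\leq16R^4d^2$. With $t=\Lambda/y_d$, the right-hand side is therefore at most $CR^4d$. It follows that
\[
 \sum_i\E(\Pi Y_i)^2\leq e^{tb}\sum_i\langle Y_i,e^{-tH}Y_i\rangle\leq CR^2d^{1-\zeta}\leq Cd/\Lambda^2.\qedhere
\]
\end{proof}

The covariance matrix of $Y$ is $A'+A''$, where $A'$ and $A''$ are the covariance matrices of $(1-\Pi)Y$ and $\Pi Y$. In the list $y_1,\dots,y_d$, replace every entry below $b$ by $y_d$, and sort the result as $z_1\leq\dots\leq z_d$. The $i$-th eigenvalue of $H$ on the range of $1-\Pi$ is at least $z_i$. For $v\in\R^d$, the function $(1-\Pi)(v\cdot Y)$ has energy at most $|v|^2$ and squared norm $\langle A'v,v\rangle$. By the min--max principle, the $i$-th largest eigenvalue of $A'$ is at most $1/z_i$.

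Hence $A'\leq D$ for a symmetric matrix $D$ with eigenvalues $1/z_i$. Lemma \ref{lem:conc}(c), the arithmetic--geometric mean inequality, and Lemma \ref{lem:half} yield
\begin{align*}
 -5\Lambda^4\leq\log\det(D+A'')&\leq\log\det D+d\log\Big(1+\frac{\Tr(D^{-1}A'')}d\Big)\\
 &\leq-\sum_i\log z_i+d\log\Big(1+\frac{y_d}\Lambda\Big).
\end{align*}
Since $z_i\geq y_d/3$, this gives first $y_d\leq4$ and then $\sum_i\log z_i\leq5d/\Lambda$.

Let $y'$ be obtained from $(y_1,\dots,y_d)$ by raising the entries in $[b,y_d/2)$ to $y_d/2$. Then $\sum_i\log\widetilde{y}'_i\leq C\zeta d$, so $e^{-C\zeta}y'\in\mathfrak K_d$. By \eqref{eq:transfer}, this point is within $O(\zeta)$ of $(\mu_1(\Omega),\dots,\mu_d(\Omega))$. This proves the first inclusion.

\subsection{Realization}
We insert eigenvalues by the classical device of rooms and passages \cite{CH53}; see \cite{CdV87} for prescription results of this kind.

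\begin{lemma}\label{lem:rooms}
Let $d\geq3$, let $U=U'\times(0,h)\subset\R^d$ with $U'$ a bounded convex domain, and let $b_1,\dots,b_r>0$. There are bounded Lipschitz domains $U_\rho$ such that, as $\rho\to0$, $|U_\rho|\to|U|$ and the spectrum of $U_\rho$ converges termwise to the spectrum of $U$ with $b_1,\dots,b_r$ adjoined.
\end{lemma}

\begin{proof}
At $r$ distinct points of the face $U'\times\{0\}$, attach outward tubes $T_j$ of length $\rho$. The cross-section of $T_j$ is a cube of side $\tau_j$, where $\tau_j^{d-1}=b_j\rho^{d+1}$; thus $\tau_j=o(\rho)$. Let $T_j$ end at the center of a face of a cube $Q_j$ of side $\rho$. The proposed limit is the spectrum of the form $\int_U|\nabla v|^2+\sum_jb_js_j^2$ in $L^2(U)\oplus\R^r$.

For the upper bound, extend $v\in C^1(\overline U)$ by $s_j\rho^{-d/2}$ on $Q_j$ and linearly along $T_j$. The energy and the norm of the extension converge to those of $(v,s)$.

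For the lower bound, let $\|u\|_{H^1(U_\rho)}\leq1$, and let $s_j\rho^{-d/2}$ be the mean of $u$ on $Q_j$. Let $e_j^-$ and $e_j^+$ be its means on the ends of $T_j$ that touch $U$ and $Q_j$, respectively. The trace inequality with exponent $\frac{2(d-1)}{d-2}$, which on $Q_j$ is scale invariant for functions of mean zero, shows that $e_j^-$ and $e_j^+-s_j\rho^{-d/2}$ are $O(\tau_j^{1-d/2})$. Since $\rho^d\tau_j^{2-d}=\tau_j/(b_j\rho)\to0$,
\[
 \int_{T_j}|\nabla u|^2\geq b_j\rho^d(e_j^+-e_j^-)^2=b_js_j^2+o(1).
\]
Poincar\'e's inequality gives $\int_{Q_j}u^2=s_j^2+o(1)$ and $\int_{T_j}u^2\leq C\rho^2+C|T_j|(e_j^-)^2=o(1)$. These estimates are uniform in $u$, so the min--max principle applies.
\end{proof}

Let $y\in\mathfrak K_d$. Put $m=\lceil\Lambda\rceil$ and $a_j=2^{j/m-1}y_d$ for $0\leq j\leq m$. Form $y'$ by rounding each entry $y_i\geq y_d/2$ up to the nearest $a_j$, and let $n_j$ be the number of entries of $y'$ equal to $a_j$. For $j<m$, put $d_j=\lfloor(1-1/\Lambda)n_j\rfloor$ if $n_j\geq\sqrt d$, and $d_j=0$ otherwise. Put $d_m=d-1-\sum_{j<m}d_j\geq d/\Lambda-1$. When $d_j>0$, let $B_j\subset\R^{d_j}$ be the ball with $\mu_1(B_j)=a_j$. Define
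\[
 U=\prod_{j:\,d_j>0}B_j\times(0,h),\qquad0<h\leq y_d^{-1/2}.
\]

Take first $h=y_d^{-1/2}$. By \eqref{eq:ballvol} and Lemma \ref{lem:ball}(a),
\begin{align*}
 2\log|U|&=d\log(2\pi e)-\sum_{j<m}d_j\log a_j-(d_m+1)\log y_d+O(\Lambda^2)\\
 &\geq d\log(2\pi e)-\sum_i\log\widetilde y_i-Cd/\Lambda.
\end{align*}
Indeed, rounding changes each logarithm by at most $1/m$, and only $O(d/\Lambda)$ entries were raised to $y_d$, each by a factor of at most $2$. Since $\sum_i\log\widetilde y_i\leq0$, we can decrease $h$ until $|U|^{2/d}=2\pi e\cdot e^{-C/\Lambda}$.

The domain $U$ has the eigenvalues $a_j$, $j<m$, with multiplicities $d_j$. By Lemma \ref{lem:ball}(a) and $2a_j\geq y_d$, its other positive eigenvalues are at least $(1-C/\sqrt d)y_d$. Use Lemma \ref{lem:rooms} to adjoin the remaining $d-\sum_{j<m}d_j$ entries of $y'$. For small $\rho$, the first $d$ nonzero eigenvalues of $U_\rho$ are within $O(1/\sqrt d)$ of the entries of $y'$. After normalizing the volume, we obtain a point of $\mathfrak I_d$ within $O(1/\Lambda)$ of $y$. This completes the proof of Theorem \ref{thm:image}.

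\subsection{The \texorpdfstring{$k$}{k}-th eigenvalue and the sum}
\begin{proof}[Proof of Corollary \ref{cor:sum}]
By Theorem \ref{thm:image}, it suffices to maximize over $\mathfrak K_d$. We have $\widetilde y_i\geq y_k/2$ for $i<k$ and $\widetilde y_i\geq y_k$ for $i\geq k$. So $y_k\leq2^{(k-1)/d}$, with equality for the vector whose first $k-1$ entries are $2^{(k-1)/d-1}$ and whose other entries are $2^{(k-1)/d}$.

For the sum, write $\widetilde y_i=2^{-s_i}y_d$ with $s_i\in[0,1]$, and let $s$ be the mean of the $s_i$. The constraint reads $y_d\leq2^s$. By convexity $2^{-s_i}\leq1-s_i/2$, so
\[
 \frac1d\sum_iy_i\leq\frac1d\sum_i\widetilde y_i\leq2^s\Big(1-\frac s2\Big)\leq\frac2{e\log2}.
\]
The last inequality is an equality at $s=2-1/\log2$. For this $s$, Lemma \ref{lem:ball}(a) and \eqref{eq:ballvol} show that the products $B(\lfloor sd\rfloor,2^{s-1})\times B(d-\lfloor sd\rfloor,2^s)$ attain the bound in the limit.
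\end{proof}

Theorem \ref{thm:image} does not resolve relative variations of order $1/d$, which is the scale separating one ball from two. Describing the spectral image at that finer scale remains an open problem.

\section*{Declaration on the Use of Artificial Intelligence}
This manuscript, including its proofs, was produced by an AI system.

\end{document}
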